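# Multicolour Ramsey lower bounds from online guessing

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $r(t;\ell)$ be the least $N$ such that every $\ell$-colouring of the edges of $K_N$ contains a monochromatic $K_t$. We write $\log$ for $\log_2$.

### Previous bounds

The Erdős–Szekeres argument gives $r(t;\ell)\le \ell^{\ell t}$, and Balister et al. [4] improved this exponentially for fixed $\ell$.

For fixed $\ell\ge3$, the lower bound was improved successively by Abbott [1], Conlon–Ferber [7], Wigderson [14] and Sawin [12]. Sawin proved $r(t;\ell)\ge 2^{0.383796(\ell-2)t+t/2+o(t)}$. Campos–Pohoata [6] and Attwa–López Vidal–Morris [3] slightly increased his constant. To my knowledge, the best current bounds are the following.

* **Fixed $\ell$.** Bradač [5] proved $r(t;\ell)=\Omega(2^{(\ell-1)t/2})$. When $\ell$ grows at least linearly with $t$, his construction gives $2^{t\ell/2+O(\ell)}$.
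* **Fixed $t$.** OpenAI [10] proved $r(3;\ell)\ge \ell^{(1/3-o(1))\ell}$; see also [13]. Lexicographic products then give $r(t;\ell)\ge\ell^{(\lfloor\log(t-1)\rfloor/3-o(1))\ell}$.

A lexicographic product of these two constructions doubles the clique number, so it loses half of Bradač's exponent.

### New results

The main theorem multiplies Bradač's bound by a factor that is superexponential in the number of colours.

**Theorem 1.** There is an absolute constant $C$ such that the following holds. Let $i\ge1$, $t>2^i$ and $\ell\ge2t$ be integers, and put $x=\min\{\ell/t,\ \ell^{1-2^{-i}}\}$. Then
$$r(t;\ell)>\left(2^{(t-2^i)/2}\,\frac{x}{(C\log^7x)^i}\right)^{\ell}.$$

Taking $i=1$ gives part (a) below. Taking $i$ to be an arbitrarily large constant gives part (b).

**Corollary 2.**

(a) There is an absolute $c>0$ such that, for all $t\ge3$ and $\ell\ge t^2$,
$$r(t;\ell)>\left(c\,2^{t/2}\,\frac{\sqrt\ell}{\log^7\ell}\right)^\ell .$$
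In particular, $r(3;\ell)\ge\ell^{(1/2-o(1))\ell}$.

(b) If $t\to\infty$ and $\ell/t\to\infty$, then $r(t;\ell)\ge 2^{t\ell/2}(\ell/t)^{(1-o(1))\ell}$.

By taking products, (a) replaces the constant $1/3$ by $1/2$ for every fixed $t\ge3$. For large fixed $t$, we can also nearly square the factor $\log t$ in the exponent.

**Theorem 3.** There is $c>0$ such that, for every sufficiently large $t$ and all $\ell\ge\ell_0(t)$,
$$r(t;\ell)\ge \ell^{\,c\,\ell\,(\log t)^2/(\log\log t)^{11}}.$$

Finally, in the regime considered in [5] and [6], we gain a factor of order $t$.

**Theorem 4.** For every fixed $\ell\ge3$, as $t\to\infty$,
$$r(t;\ell)\ge(1-o(1))\,\frac te\,2^{(\ell-1)t/2}.$$

Theorem 4 is only a small refinement of Bradač's argument, and **the exponential rate for fixed $\ell$ is not improved here**. The larger gains in Theorems 1 and 3 require $\ell/t\to\infty$.

### Ideas and credit

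Section 2 uses Bradač's graph inside Wigderson's random product. Section 4 builds on the palette construction of [10], which colours edges between blocks using a hat-guessing argument related to [2].

There are three new ingredients.

1. A guess may depend on earlier coordinates of the vertex being guessed. This permits the halving algorithm from online learning [9], and reduces the number of colours needed for $H$ labels from about $H^2$ to about $H$.
2. The guesses can preserve a rank certificate, so the clique number grows only additively.
3. For Theorem 3, bilinear forms supported on antichains restrict the cliques in a long lexicographic product.

All proofs are self-contained.

## 2. Colourings with a rank certificate

An **$(n,d)$-system** with $k$ main colours and $f$ extra colours consists of a finite set $V$, graphs $G_1,\dots,G_k,F_1,\dots,F_f$ on $V$ whose union is complete, and vectors $a_c(v),b_c(v)\in\mathbb F_2^n$ for $c\in[k]$ and $v\in V$. We require that:

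* every $F_j$ has clique number at most $n$;
* for every clique $K$ of $G_c$, the matrix $(\langle a_c(u),b_c(v)\rangle)_{u,v\in K}$ has rank at least $|K|-d$.

This matrix has rank at most $n$, so $|K|\le n+d$. Hence a system shows that
$$r(n+d+1;\,k+f)>|V|. \tag{1}$$
A single vertex, with all its vectors equal to $(1,0,\dots,0)$, is an $(n,0)$-system for any number of colours.

**Lemma 5.** There are numbers $A_\tau=\exp(O(\log^2\tau))$ with the following property. For all $n,s\ge1$, with $\tau=n+1$, there is an $(n,0)$-system with $s$ main colours, one extra colour, and at least
$$\Big(1-\frac1\tau\Big)\Big\lfloor (n!)^{1/n}\big(2^{\tau/2}A_\tau^{-1/n}\big)^s\Big\rfloor$$
vertices. In particular, there is one with at least $(c_02^{n/2})^s$ vertices, where $c_0\in(0,1]$ is absolute.

*Proof.* For $v\in[N]$ and $c\in[s]$, choose $(a_c(v),b_c(v))$ independently and uniformly among the pairs with inner product $1$. For $u<v$, put $uv$ in $G_c$ if $\langle a_c(u),b_c(v)\rangle=0$. The matrix of a clique is triangular with unit diagonal, so it has full rank. Let $F$ consist of the uncovered pairs.

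To count cliques in $F$, first take independent uniform vectors $a_1,b_1,\dots,a_\tau,b_\tau$. Let $\mathcal E$ be the event that $\langle a_i,b_j\rangle=1$ for all $i\le j$, and let $r_j$ be the rank of $a_1,\dots,a_j$. Given the $a_i$, the probability of $\mathcal E$ is at most $\prod_j2^{-r_j}$.

Fix the set of steps at which the rank does not increase, and suppose it has size $\delta$. Each such step has conditional probability $2^{r_j-n}$, so it contributes $2^{-n}$ in total. The other steps contribute at most $2^{-1},\dots,2^{-(\tau-\delta)}$. Therefore
$$\Pr(\mathcal E)\le\sum_\delta\binom\tau\delta2^{-n\delta-\binom{\tau-\delta+1}2}
=2^{-\binom{\tau+1}2}\sum_\delta\binom\tau\delta2^{\delta-\binom\delta2}.$$
The last sum is $\exp(O(\log^2\tau))$. Conditioning on $\langle a_i,b_i\rangle=1$ for all $i$ divides the probability by $((1-2^{-n})/2)^\tau$. So a given $\tau$-set is independent in $G_c$ with probability at most $A_\tau2^{-\binom\tau2}$, for suitable $A_\tau=\exp(O(\log^2\tau))$.

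Let $N$ be the integer part in the statement. The expected number of copies of $K_\tau$ in $F$ is at most
$$\frac{N^\tau}{\tau!}\Big(A_\tau2^{-\binom\tau2}\Big)^s\le \frac N\tau .$$
Delete one vertex from each copy. The last assertion follows because $A_\tau^{1/n}$ is bounded and a one-vertex system always exists. ∎

*Proof of Theorem 4.* Apply Lemma 5 and (1) with $n=t-1$ and $s=\ell-1$. We have $(n!)^{1/n}\ge n/e$ and $A_t^{1/n}\to1$. ∎

## 3. An online guessing game

In Sections 3 and 4, $\lambda\ge\lambda_0$ is an integer, $p\in[6\lambda^3,12\lambda^3]$ is a prime, $h$ is an integer with $1\le h\le2^\lambda$, and $H=ph$. We choose the absolute constant $\lambda_0\ge2$ so that these conditions imply
$$\ln(2H)\le\lambda,\qquad 4\lambda H<2^{3\lambda/2},\qquad p^2h\le2^{2\lambda}. \tag{2}$$

Let $\Omega=[H]\times\mathbb F_2$. The *time* of a symbol $(j,\varepsilon)\in\Omega$ is $j$. The *record at time $j$* of a word $y\in\Omega^B$ is its restriction to the coordinates whose symbols have time $j$.

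An *online strategy* acts at times $j=1,\dots,H$. At time $j$ it knows only the records of $y$ at earlier times, and it may place bets of the form "$y_c=(j,\varepsilon)$". It may bet on each coordinate **at most once** during the whole game.

**Lemma 6.** Let $|B|=3\lambda^2$ and $|A|\ge12\lambda^3H$. Let $Y\subseteq\Omega^B$ be the set of words in which at least $3\lambda$ distinct times occur. There are a map $\Gamma:Y\to\Omega^A$ and online strategies $S_x$, for $x\in\Omega^A$, such that every $(x,y)\in\Omega^A\times Y$ satisfies at least one of the following:

* $\Gamma(y)_c=x_c$ for some $c\in A$;
* $S_x$ places a correct bet against $y$.

*Proof.* Choose the words $\Gamma(y)$ independently and uniformly, and put
$$\Lambda(x)=\{y\in Y:\Gamma(y)_c\ne x_c\text{ for all }c\in A\}.$$
A given $y$ lies in $\Lambda(x)$ with probability at most $e^{-|A|/(2H)}$. By (2), $|Y|\le e^{3\lambda^3}\le e^{|A|/(4H)}$. So the probability that some $\Lambda(x)$ has more than $4\lambda H$ members is at most
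$$e^{\lambda|A|}\,e^{-(4\lambda H+1)|A|/(4H)}<1.$$
Fix $\Gamma$ such that $|\Lambda(x)|\le4\lambda H<2^{3\lambda/2}$ for all $x$.

The strategy $S_x$ keeps a set of *candidates*, namely the members of $\Lambda(x)$ consistent with the records seen so far. Suppose that more than half of the candidates have the same record at the current time, and that this record contains a coordinate not yet bet on. Then $S_x$ bets on the first such coordinate, as that record predicts. Otherwise it does not bet.

Suppose that $y\in\Lambda(x)$ and no bet is correct. Call a time *surprising* if at most half of the current candidates share the record of $y$ at that time. The word $y$ always remains a candidate, so there are fewer than $3\lambda/2$ surprising times. A bet at an unsurprising time would be correct, so there are also fewer than $3\lambda/2$ bets.

If $y$ has a nonempty record at an unsurprising time, then every coordinate in that record has already been bet on. Different records involve disjoint coordinates, so this happens fewer than $3\lambda/2$ times. Thus fewer than $3\lambda$ times occur in $y$, contradicting $y\in Y$. ∎

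## 4. Amplification

### Schedules

Choose $h$ distinct polynomials over $\mathbb F_p$ of degree at most $\lambda$ with zero constant term, and add every constant to each of them. Number the resulting $H$ polynomials $1,\dots,H$ and call them *levels*.

Call the points of $\mathbb F_p^2$ *classes*. A class *belongs* to a level if it lies on the graph of that polynomial. Each level has $p$ classes, each class belongs to $h$ levels, and two levels share at most $\lambda$ classes.

Given $w\ge1$, put $s=pw$ and $k=sH$. Distribute the colours $[k]$ among the classes, $wh$ to each. A *schedule* is a map $\sigma:[k]\to[H]$ that sends exactly $w$ colours of each class to each level to which that class belongs. Its *palette* at level $j$ is $\sigma^{-1}(j)$, a set of size $s$.

**Lemma 7.** There is a set $\Sigma$ of at least $(h/6)^k$ schedules with the following property. If $P,Q$ are the palettes of two members of $\Sigma$ at the first level where their palettes differ, then $|P\setminus Q|=|Q\setminus P|\ge3\lambda^2w$.

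*Proof.* The total number of schedules is $((wh)!/w!^h)^{p^2}\ge(h/e)^k$. Build schedules level by level. The number of choices for the next palette does not depend on the earlier choices.

Put $\Delta=3\lambda^2w$. The classes of a level contain $sh$ colours. So for each choice $P$, the number of choices $Q$ with $|P\setminus Q|<\Delta$ is at most
$$(es/\Delta)^\Delta(esh/\Delta)^\Delta\le(p^2h)^\Delta\le2^{6\lambda^3w}\le2^s.$$
At every step we can therefore greedily keep at least a $2^{-s}$ fraction of the choices, pairwise separated as required. This leaves at least $2^{-k}(h/e)^k\ge(h/6)^k$ schedules. ∎

### The construction

**Proposition 8.** Suppose that $p\mid s$ and $s\ge4\lambda pH$. Suppose there is an $(n,d)$-system with $s$ main colours, $f$ extra colours and $N$ vertices. Then there is an $(n,2d+1)$-system with $sH$ main colours, $fH$ extra colours and at least $(h/6)^{sH}N^H$ vertices.

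*Proof.* Let $V$ be the old vertex set, and take $\Sigma$ from Lemma 7 with $w=s/p$. The new vertex set is $\Sigma\times V^H$. The *entry at level $j$* of a vertex $v=(\sigma_v;z_1,\dots,z_H)$ is $(\sigma_v^{-1}(j),z_j)$.

Identify each palette, in increasing order, with the set of old main colours. If $\sigma_v(c)=j$, let $a_c(v),b_c(v)$ be the old vectors of $z_j$ in the colour corresponding to $c$. These vectors depend only on the entry of $v$ at level $j$.

Consider two vertices whose entries first differ at level $j$. We call $j$ their *splitting level*.

**Type I: their level-$j$ palettes agree.** Their coordinates $z_j$ then differ, and we copy the old graphs on this pair. An old main colour becomes the corresponding member of the palette. An old extra colour $\nu$ becomes the new extra colour $(\nu,j)$.

**Type II: their level-$j$ palettes differ.** Make the following choices once for each level and each such pair of palettes. Name the palettes $P,Q$, and put $A=Q\setminus P$, so that $|A|\ge3\lambda^2w\ge12\lambda^3H$. Choose $B\subseteq P\setminus Q$ consisting of $3\lambda^2$ colours from distinct classes. This is possible because $P$ has at most $w$ colours in each class. Fix $\Gamma$ and the strategies from Lemma 6.

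For $c\in A\cup B$, one of the two vertices schedules $c$ at level $j$ and the other schedules it later. Call these vertices *early* and *late* for $c$. Give $c$ the symbol
$$\big(\sigma_{\rm late}(c),\ \langle a_c({\rm early}),b_c({\rm late})\rangle\big)\in\Omega .$$
This symbol depends on the early vertex only through its entry at level $j$.

The symbols form words $x\in\Omega^A$ and $y\in\Omega^B$. Each later level shares at most $\lambda$ classes with level $j$, so at most $\lambda$ symbols of $y$ have any given time. Hence $y\in Y$.

Put the pair in $G_c$ if $c\in A$ and $\Gamma(y)_c=x_c$, or if $c\in B$ and $S_x$ bets correctly on $c$. By Lemma 6, the pair is covered.

**Extra colours.** A clique in colour $(\nu,j)$ projects injectively, through $z_j$, to a clique in the old colour $\nu$. So it has at most $n$ vertices.

**Main colours.** Fix $c$ and write $\tau(v)=\sigma_v(c)$. Every edge $uv$ of $G_c$ has splitting level $\min\{\tau(u),\tau(v)\}$. It has type I exactly when $\tau(u)=\tau(v)$.

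*Claim.* If $u,v,v'$ form a triangle in $G_c$ and $\tau(u)<\tau(v)\le\tau(v')$, then
$$\tau(v)=\tau(v')\quad\text{and}\quad\langle a_c(u),b_c(v)\rangle=\langle a_c(u),b_c(v')\rangle .$$

The vertices $v,v'$ have the same entries at all levels below $\tau(v)$, including level $j=\tau(u)$. So $uv$ and $uv'$ use the same game. We must show that they give $c$ the same symbol.

If $c\in A$, then $v,v'$ are early for the colours of $B$, so the two pairs have the same word $y$. Both give $c$ the symbol $\Gamma(y)_c$.

If $c\in B$, then $v,v'$ are early for the colours of $A$, so the two pairs have the same word $x$. Their words on $B$ have the same records at all times below $\tau(v)$. Thus $S_x$ places the same bets in both games up to and including time $\tau(v)$. The correct bet on $c$ for $uv$ is placed at time $\tau(v)$. It is therefore also the unique bet on $c$ for $uv'$, where it must again be correct. This proves the claim.

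Now let $K$ be a clique of $G_c$. Let $K_1$ be the set of its vertices with minimal $\tau$, and let $K_2=K\setminus K_1$. By the claim, $\tau$ is constant on $K_2$. So each nonempty $K_i$ is a copy of an old clique, with the same vectors, and its matrix $M_i$ has rank at least $|K_i|-d$.

The matrix of $K$ has the form
$$\begin{pmatrix}M_1&X\\ *&M_2\end{pmatrix}.$$
By the claim, every row of $X$ is constant, so replacing $X$ by zero changes the rank by at most one. The rank is therefore at least
$$\operatorname{rank}M_1+\operatorname{rank}M_2-1\ge|K|-(2d+1).\qquad∎$$

## 5. Proof of Theorem 1

Put $n=t-2^i$ and $\lambda=\max\{\lambda_0,\lceil\log x\rceil\}$, and fix a prime $p\in[6\lambda^3,12\lambda^3]$. Let $y=x^{1/(2^i-1)}$ and $y_j=y^{2^{j-1}}$ for $j\in[i]$. Then
$$y_1\cdots y_i=x,\qquad y^{2^i}\le\ell .$$
Set
$$T=c_02^{n/2}\,\frac{x}{(24\lambda p^2)^i}.$$
Since $\lambda p^2=O(\log^7x)$, it suffices to prove $r(t;\ell)>(T/2)^\ell$.

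We will apply Proposition 8 in stages $j=1,\dots,i$, with
$$h_j=\lfloor y_j/(2\lambda p^2)\rfloor,\qquad H_j=ph_j .$$
If $h_j=0$, we skip stage $j$ and instead set $H_j=1$.

If every stage is skipped, then $T\le c_02^{n/2}$. In this case Lemma 5 with $s=\ell-1$ suffices, because $2^{n/2}\le2^\ell$.

Otherwise $J=H_1\cdots H_i\le x/(2\lambda p)$. Let $s_0$ be the largest multiple of $p$ with $(s_0+1)J\le\ell$, and put $k=s_0J$. Then
$$\ell-k<(p+1)J\le x/\lambda\le\ell/2 .$$

Start from the system of Lemma 5 with $s_0$ main colours. Before any stage $j$ that is performed, the number of main colours is divisible by $p$ and equals
$$\frac{k}{H_j\cdots H_i}\ge\frac{\ell}{2}\cdot\frac{2\lambda p}{y_j\cdots y_i}\ge\lambda p\,y_j\ge4\lambda pH_j .$$
So Proposition 8 applies.

The final system is an $(n,d)$-system with $d\le2^i-1$, and it uses $(s_0+1)J\le\ell$ colours in total. To estimate its size, consider the number of vertices raised to the power one over the number of main colours. Stage $j$ multiplies this quantity by at least $h_j/6$ if it is performed, and by $1$ if it is skipped. In either case the factor is at least $y_j/(24\lambda p^2)$. So the final system has at least $T^k$ vertices.

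Finally, $T\le2^{t/2+\lambda}$ and $x\le\ell/t$, so
$$T^{\ell-k}\le2^{(t/2+\lambda)x/\lambda}\le2^\ell .$$
Hence $T^k\ge(T/2)^\ell$, and (1) completes the proof. ∎

## 6. Proof of Theorem 3

We first need a version of the triangle construction in which every pair receives many colours.

**Lemma 9.** In the setting of Lemma 7, suppose that $q\mid w$ and $w\ge4\lambda Hq$. Then there are triangle-free graphs $G_1,\dots,G_k$ on $\Sigma$ such that every pair lies in at least $q$ of them, and every edge $\sigma\sigma'$ of $G_c$ satisfies $\sigma(c)\ne\sigma'(c)$.

*Proof.* Use the construction of Proposition 8 with a one-vertex old system, but play $q$ games for each pair of palettes $P,Q$.

Take $3\lambda^2w$ colours of $P\setminus Q$, list them class by class, and deal them cyclically into $w$ piles. Each pile has $3\lambda^2$ colours from distinct classes. Use $q$ of the piles as the sets $B$. Use $q$ disjoint subsets of $Q\setminus P$, each of size $12\lambda^3H$, as the sets $A$.

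Each game covers the pair. The games use disjoint colours, so the proof of the claim is unchanged. There are no type I edges, so adjacent vertices have different values of $\tau$. The claim then excludes triangles. ∎

The next lemma supplies the antichains. Its second step follows Kaufman's second-moment argument for projections [8].

**Lemma 10.** Let $R=2^m$ with $m\ge2$. There are integers $D=O(m^3)$ and $g=O(m^4)$ with $g\ge3$, vectors $\varphi_j,d_j\in\mathbb Z^D$ with $d_j\ne0$ and $\varphi_j\cdot d_j=0$, and sets $M_{j,\gamma}\subseteq\{j+1,\dots,R\}^2$, for $j\in[R]$ and $\gamma\in[g]$, such that:

(a) distinct pairs $(\alpha,\beta),(\alpha',\beta')\in M_{j,\gamma}$ satisfy $(\alpha-\alpha')(\beta-\beta')<0$;

(b) every $(\alpha,\beta)\in M_{j,\gamma}$ satisfies $(\varphi_\alpha\cdot d_j)(\varphi_\beta\cdot d_j)<0$;

(c) every $S\subseteq[R]$ with $|S|\ge5m\sqrt R$ contains a *conflict*, meaning elements $j,\alpha,\beta$ with $(\alpha,\beta)\in M_{j,\gamma}$ for some $\gamma$.

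*Proof.* Put $\kappa=5m$.

**Step 1: the vectors.** Random sign vectors and Hoeffding's inequality give unit vectors $\psi_1,\dots,\psi_R$ in dimension $O(m^3)$ with $|\psi_\alpha\cdot\psi_\beta|\le1/(10\kappa)$ for $\alpha\ne\beta$. Let $\xi_1,\dots,\xi_R$ be independent standard Gaussian vectors in the same space.

For a $\kappa$-set $U\subseteq[R]$, the covariance matrix of $(\psi_\alpha\cdot\xi_j)_{\alpha\in U}$ has all its eigenvalues in $[0.9,1.1]$. Comparing Gaussian densities, these $\kappa$ numbers all have the same sign with probability at most
$$2\,(11/9)^{\kappa/2}2^{-\kappa}\le R^{-3}.$$
Since $R^{2\kappa}R^{-3\kappa}<1$, we may fix the $\xi_j$ so that, for every $\kappa$-set $U$, fewer than $\kappa$ indices $j$ give a constant sign on $U$. We may also assume that no product $\psi_\alpha\cdot\xi_j$ vanishes. Perturb and rescale the vectors to make them integral without changing any sign.

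Put
$$\varphi_\alpha=(\alpha\psi_\alpha,-\psi_\alpha),\qquad d_j=(\xi_j,j\xi_j).$$
Then $\varphi_\alpha\cdot d_j=(\alpha-j)\,\psi_\alpha\cdot\xi_j$.

For a set $U$ with $|U|\ge\kappa$, call $j$ *lopsided for $U$* if one of the two signs occurs fewer than $|U|/(2\kappa)$ times among the numbers $\psi_\alpha\cdot\xi_j$, $\alpha\in U$. A lopsided index has constant sign on a random $\kappa$-subset of $U$ with probability at least $1/2$. Hence fewer than $2\kappa$ indices are lopsided for $U$.

**Step 2: the antichains.** Independently for each $(j,\gamma)$, choose $\theta\in[1,2]$ and $b\in\{0,\dots,m\}$ uniformly, and then choose $z\in\{1,\dots,3\cdot2^b\}$ uniformly. Define
$$\pi_\theta(\alpha,\beta)=(\beta-j)+\lfloor\theta(\alpha-j)\rfloor .$$
Let $M_{j,\gamma}$ consist of the pairs in $\{j+1,\dots,R\}^2$ that satisfy $\pi_\theta(\alpha,\beta)=z$ and the sign condition in (b). Since $\theta\ge1$, property (a) holds.

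For a nonempty set $U\subseteq[R]$, let $W$ be the size of the smallest integer interval containing it. Call $U$ *critical* if $|U|\ge\kappa\sqrt W$ and $|U\cap I|\le2\kappa\sqrt{|I|}$ for every interval $I$. A critical set has $|U|\ge\kappa^2$.

Every $S$ with $|S|\ge\kappa\sqrt R$ contains a critical set. Indeed, intersect $S$ with a shortest nonempty interval $I$ satisfying $|S\cap I|\ge\kappa\sqrt{|I|}$.

Fix a critical $U$, and let $U^+$ consist of its largest $\lceil|U|/2\rceil$ elements. At least $\lfloor|U|/2\rfloor-2\kappa\ge|U|/4$ elements of $U\setminus U^+$ are not lopsided for $U^+$. Fix such an element $j$, and let $\Pi\subseteq U^+\times U^+$ be the set of pairs satisfying the sign condition for $j$. Then
$$|\Pi|\ge|U^+|^2/(4\kappa)\ge\kappa W/16 .$$

If two distinct pairs have the same image under $\pi_\theta$, then $\alpha\ne\alpha'$ and
$$|\beta-\beta'+\theta(\alpha-\alpha')|<1 .$$
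This requires $|\beta-\beta'|\le2|\alpha-\alpha'|$, and it has probability at most $2/|\alpha-\alpha'|$. Given $(\alpha,\beta)$, criticality leaves $O(\kappa^22^a)$ possible pairs $(\alpha',\beta')$ with $2^a\le|\alpha-\alpha'|<2^{a+1}$. Summing over $a$, the expected number of ordered pairs of elements of $\Pi$ with equal images is $O(\kappa^2m|\Pi|)$. By Cauchy–Schwarz and Jensen's inequality,
$$\mathbb E|\pi_\theta(\Pi)|=\Omega\big(|\Pi|/(\kappa^2m)\big)=\Omega(W/m^2).$$

The image lies in $[3W]$, and $W\le2^b<2W$ holds with probability $1/(m+1)$. So each $M_{j,\gamma}$ meets $\Pi$ with probability $\Omega(m^{-3})$. For a suitable $g=O(m^4)$, all $g$ of these sets miss $\Pi$ with probability at most $R^{-8}$.

By independence over $j$, the set $U$ has no conflict with probability at most $R^{-2|U|}$. Since $\sum_{u\ge1}R^uR^{-2u}<1$, some choice satisfies (c). ∎

### The colouring

Let $m$ be the largest integer with $10m^22^{m/2}<\log t$, and apply Lemma 10. Then
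$$R=\Theta\big((\log t)^2/(\log\log t)^4\big),\qquad gD=O\big((\log\log t)^7\big).$$
From now on $t$ is fixed and $\ell\to\infty$.

**Parameters.** Put $h=\lfloor\ell^{1/(4gD)}\rfloor$ and $\lambda=\lceil\log h\rceil$, and choose $p$ and $H$ as in Section 3. Choose a prime $\rho\in(H,2H]$ and put $q=\rho^g$. For a multiple $w$ of $q$, put
$$k=pwH,\qquad L=2Dk\max_j\|d_j\|_\infty .$$
Take the largest such $w$ with $L^D\le\ell$. Since $4\lambda pH^2q=h^{g+2+o(1)}=o(\ell^{1/D})$, we have $w\ge4\lambda Hq$ and $L^D=(1-o(1))\ell$. Take $\Sigma$ and the graphs from Lemma 9.

**Colours and segments.** The colours are the points of the box $[L]^D$. For each *round* $j\in[R]$, cut every maximal progression with difference $d_j$ in the box into *segments* of $k$ consecutive points, discarding the final remainder. If a point $c$ is discarded, then $c+kd_j$ lies outside the box. So the segments of each round cover at least half of the box.

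Order all segments first by round. Within round $j$, order them by the value of $\varphi_j\cdot c$, which is constant on each segment, and break ties arbitrarily. Write $E(c,j)$ for the round-$j$ segment containing $c$, when it exists. Identify every segment with $[k]$.

**Vertices.** A vertex $u$ assigns a schedule $u_E\in\Sigma$ to every segment $E$. The number of vertices is at least
$$(h/6)^{RL^D/2}=\ell^{(1-o(1))R\ell/(8gD)},$$
which is as large as Theorem 3 requires. Put
$$\chi_{c,j}(u)=u_{E(c,j)}(c)\in[H]\subseteq\mathbb F_\rho ,$$
and put $\chi_{c,j}=0$ if $E(c,j)$ does not exist.

**Edges.** Fix a linear order on $\Sigma$. For each pair of schedules, fix $q$ of the graphs containing that pair, and a bijection from their indices to $\mathbb F_\rho^g$.

Suppose that $u,v$ first differ at a segment $E$ of round $j$, with $u_E<v_E$. We say that they *split in round $j$*. The $q$ indices fixed for $\{u_E,v_E\}$ form a set of colours $\mathcal T\subseteq E$. For $\gamma\in[g]$, define
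$$\Phi_\gamma(u,v)=\sum_{c\in\mathcal T}\ \sum_{(\alpha,\beta)\in M_{j,\gamma}}\chi_{c,\alpha}(u)\,\chi_{c,\beta}(v). \tag{3}$$
Colour $uv$ with the member of $\mathcal T$ that corresponds to $(\Phi_1(u,v),\dots,\Phi_g(u,v))$.

Omit the terms of (3) in which a segment does not exist. Each remaining term involves a pair of segments $(E(c,\alpha),E(c,\beta))$. These pairs have the following *antichain property*:

> For two different terms, the first segments are in one strict order and the second segments are in the opposite strict order.

If the terms have different $(\alpha,\beta)$, this follows from Lemma 10(a). Otherwise their colours differ by a nonzero multiple of $d_j$, and it follows from Lemma 10(b).

### Bounding the cliques

Let $K$ be a clique of colour $c$. If two of its vertices split in round $j$, then they first differ at $E(c,j)$. Their schedules there are adjacent in the graph corresponding to $c$, so their values of $\chi_{c,j}$ differ.

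We show by induction on $|K|$ that there is a family $\mathcal S(K)$ of exactly $|K|$ conflict-free subsets of $[R]$, each consisting of rounds in which some pair of $K$ splits. This count is modelled on the signature argument of Pach, Solymosi and Tardos [11].

For a single vertex, take $\{\emptyset\}$. Otherwise let $j$ be the first round in which a pair of $K$ splits. By triangle-freeness, exactly two schedules occur at $E(c,j)$. They partition $K$ into $K_0$ and $K_1$, where $K_0$ has the smaller schedule. Pairs inside either part split after round $j$. Define
$$\mathcal S(K)=\mathcal S(K_0)\cup\mathcal S(K_1)\cup\{S\cup\{j\}:S\in\mathcal S(K_0)\cap\mathcal S(K_1)\}.$$
This family has $|K_0|+|K_1|$ members.

Suppose a new member $S\cup\{j\}$ contains a conflict. Since $S$ is conflict-free and its elements exceed $j$, there are $\alpha,\beta\in S$ with $(\alpha,\beta)\in M_{j,\gamma}$ for some $\gamma$. Choose $u,u'\in K_0$ splitting in round $\alpha$, and $v,v'\in K_1$ splitting in round $\beta$.

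The four cross pairs use the same set $\mathcal T$ and the same bijection, and they all have colour $c$. So they have the same value of $\Phi_\gamma$. Taking the alternating sum gives
$$0=\sum_{c'\in\mathcal T}\ \sum_{(\alpha',\beta')\in M_{j,\gamma}}\big(\chi_{c',\alpha'}(u)-\chi_{c',\alpha'}(u')\big)\big(\chi_{c',\beta'}(v)-\chi_{c',\beta'}(v')\big).$$

The term $(c,\alpha,\beta)$ is nonzero. By the antichain property, every other term has its first segment before $E(c,\alpha)$ or its second segment before $E(c,\beta)$. In the first case $u,u'$ agree on that segment, and in the second case $v,v'$ do. So every other term vanishes. This contradiction completes the induction.

By Lemma 10(c), every member of $\mathcal S(K)$ has fewer than $5m\sqrt R$ elements. Therefore
$$|K|\le(R+1)^{5m\sqrt R}\le2^{10m^2\sqrt R}<t .$$
This proves Theorem 3. ∎
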